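# Stability of Minkowski space in quadratic gravity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the global nonlinear stability of Minkowski space in Stelle's quadratic gravity, for all nontachyonic couplings and without symmetry assumptions. This fourth order theory contains a massive spin 2 field of negative energy, the Ostrogradsky ghost. We work in a generalized harmonic gauge adapted to the ADM mass, and obtain sharp decay from model operators at null and timelike infinity. The coupling of the ghost to the curvature loses a derivative in the energy estimates. We remove this loss by a pseudodifferential normal form which exploits the oscillation of the massive fields at timelike infinity. As an application, we construct geodesically complete, asymptotically flat solutions on $\mathbb R^4$ with negative mass.

## 1. Introduction

We show that small localized perturbations of Minkowski space disperse in *quadratic gravity*, the four-dimensional theory with Lagrangian
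$$R+\frac{R^2}{6m_0^2}-\frac{|\mathrm{Weyl}|^2}{2m_2^2}.$$
Stelle [St1, St2] showed that this theory is renormalizable, and that its linearization describes a massless graviton, a scalar of mass $m_0$, and a spin 2 field of mass $m_2$. The last field has negative energy. Positive and negative energy waves can therefore grow together without violating energy conservation, and this is commonly expected to make the theory unstable [Wo]. We prove that no such instability occurs for small data.

We use the signature $(-,+,+,+)$, and write $\eta$ for the Minkowski metric and $G$ for the Einstein tensor. With $\zeta=\frac13(1-m_2^2/m_0^2)$, the field equation is
$$\begin{aligned}(\Box_g-m_2^2)G_{\mu\nu}&+\zeta(g_{\mu\nu}\Box_g-\nabla_\mu\nabla_\nu)R+2R_{\mu\alpha\nu\beta}R^{\alpha\beta}\\&-\tfrac12|\mathrm{Ric}|^2g_{\mu\nu}-(1-\zeta)R\big(R_{\mu\nu}-\tfrac14Rg_{\mu\nu}\big)=0.\end{aligned}\tag{1.1}$$
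An *initial data set* $(\gamma,k,S_0,S_1)$ on $\mathbb R^3$ prescribes the induced metric, the second fundamental form, and the values of $\mathrm{Ric}$ and of its normal derivative. The constraint equations are recalled in Appendix A.

For $M\in\mathbb R$ and $t\geq1$, put
$$h^0=\chi_0(r/t)\Big(\frac{2M}{r}(dt^2-dr^2)-\frac{4M\log r}{r}\,r^2g_{\mathbb S^2}\Big),\tag{1.2}$$
where $\chi_0$ is smooth, vanishes on $[0,\frac14]$, and equals $1$ on $[\frac12,\infty)$. The bracket is the part linear in $M$ of the Schwarzschild metric in tortoise coordinates. Let $\gamma_M$ be the metric induced by $\eta+h^0$ on $\{t=1\}$.

**Theorem 1.1.** *Let $0<m_2<\infty$ and $0<m_0\leq\infty$. There exists $N_0\in\mathbb N$ such that the following holds for all sufficiently small $\epsilon_0$. Suppose that a smooth initial data set satisfies the constraint equations and*
$$|M|+\sum_{j\leq N_0}\Big(\|\langle r\rangle^{\frac14+j}\partial^j(\gamma-\gamma_M)\|_{L^2}+\|\langle r\rangle^{\frac54+j}\partial^jk\|_{L^2}\Big)+\|\langle r\rangle^{N_0}(S_0,S_1)\|_{H^{N_0}}\leq\epsilon_0.\tag{1.3}$$
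*Then (1.1) has a smooth solution $g$ on $[1,\infty)\times\mathbb R^3$ with these data at $t=1$. It is future causally geodesically complete, and for every $a>0$,*
$$|g-\eta|\leq C_a\epsilon_0(t+r)^{-1+a},\qquad|\mathrm{Ric}(g)|\leq C\epsilon_0(t+r)^{-3/2}.\tag{1.4}$$

The case $m_0=\infty$ is Einstein–Weyl gravity. If $m_0^2$ or $m_2^2$ is negative, already the linearized equation has exponentially growing solutions. The sign of the ADM mass $M$ is not restricted, and the ghost can indeed dominate:

**Theorem 1.2.** *There are time symmetric initial data sets satisfying (1.3), with $\epsilon_0$ arbitrarily small, for which $M<0$. Thus (1.1) has causally geodesically complete, asymptotically flat solutions on $\mathbb R^4$ with negative mass.*

For Einstein's equation, the stability of Minkowski space is due to Christodoulou–Klainerman [CK]. Lindblad–Rodnianski [LR] proved it in harmonic gauge, and Hintz–Vasy [HV] obtained full asymptotic expansions. Massive scalar matter was treated by LeFloch–Ma [LM1, LM2] and Ionescu–Pausader [IP]. The work [LM2] also addresses $f(R)$ gravity, which includes the limit $m_2=\infty$ and has no ghost. Massive spin 2 fields of positive energy appear in the Kaluza–Klein stability theorems [ABWY, HSW], where the equations are of second order.

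For (1.1), local well-posedness goes back to Noakes [No]; see also [FHK]. Salvio [Sa] argued for metastability at low energies, and Held–Lim [HL] carried out numerical evolutions. Stability in the presence of ghosts has been shown for certain mechanical systems [DMV], and discussed for scalar field models by Held [He]. To our knowledge, Theorem 1.1 is the first global nonlinear stability result for (1.1) with $m_2<\infty$.

### 1.1. Model operators and the ghost

We take our organizing principle from [HV]. One uses a background whose light cones match the ADM mass, proves high regularity with imprecise decay rates, and then recovers sharp decay from a model operator at each boundary at infinity. At null infinity, the model is a transport equation in which the weak null condition appears as a nilpotent coupling. At timelike infinity, our model for the massive fields is a harmonic oscillator, as in [Kl, LM1]. We use a continuity argument in place of the Newton iteration of [HV], and so do not need constraint damping.

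The difficulty specific to (1.1) is visible in the schematic system
$$\Box h=m^2v,\qquad(\Box-m^2)v=v\,\partial^2h.$$
Here $h$ is one derivative more regular than $v$. Passing to $u=h-v$ diagonalizes the linear part, but forfeits that derivative. If we keep $h$, then along a light ray the high frequency amplitudes $X$ of $\partial v$ and $Y$ of $\partial^2h$ formally obey
$$Y'=X,\qquad X'=aY,\qquad|a|\lesssim\epsilon t^{-3/2},$$
where $a$ is the low frequency part of $v$. Size alone gives only the bound $\exp(C\epsilon^{1/2}t^{1/4})$.

However, the model operator at timelike infinity shows that $a$ oscillates, so that $a\approx A'$ with $|A|\lesssim\epsilon t^{-3/2}$. Then $(X-AY)'\approx-AX$, and the coupling is nilpotent up to integrable terms. Since $A$ depends on the direction of the ray, the correction is pseudodifferential. It is constructed in Lemma 6.3, which is the main new step, and it is a normal form in the sense of Shatah [Sh].

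Several other tools are adapted from earlier work. The weighted energy and Hardy inequalities come from [Al, LR], and tortoise coordinates are also used in [KL]. The foliation, the pointwise estimates, and the hierarchy in the number of Lorentz fields follow [LM1, LM2]. Estimates for the metric below the energy level are used in [IP].

### 1.2. Outline of the paper

In §2, we introduce the asymptotic regions and prove estimates for the flat wave operator. In §3, we derive the gauge-fixed system and state the bootstrap assumption. Decay with small losses is proved in §4 and sharpened in §5. The top order estimate in §6 completes the proof of Theorem 1.1, and §7 contains the proof of Theorem 1.2.

## 2. Geometric setup

### 2.1. Asymptotic regions and vector fields

We work in $t\geq1$ and set
$$\varrho=t+r,\quad q=t-r,\quad\langle q\rangle=1+|q|,\quad\omega=x/r,\quad s=\max(t^2-r^2,2t-1)^{1/2}.$$
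Then $s\leq t\leq s^2$. The level set $\Sigma_\sigma=\{s=\sigma\}$ is a hyperboloid in $q\geq1$ and a hyperplane in $q\leq1$. The set $D_\sigma=\{s\leq\sigma\}$ contains the Minkowskian causal past of each of its points.

For a small absolute constant $c>0$, let
$$W=\{\langle q\rangle\leq t^{1/10}\},\qquad\Omega=\{q\geq1,\ t\leq s^{1+c}\}.$$
These are the regions in which we use the model operators at null and timelike infinity. We have $|q|\leq t/10$ in $W$, and $\langle q\rangle\gtrsim\varrho^{1/10}$ outside $W$. Moreover, $q\gtrsim t^{1-2c}$ in $\Omega$, and $q\leq t^{1-c}$ outside $\Omega$.

We write $Z$ for a translation $\partial_\mu$ or a Lorentz field $L_{\mu\nu}=x_\mu\partial_\nu-x_\nu\partial_\mu$. These act on Cartesian components, and $|f|_n=\sum_{|I|\leq n}|Z^If|$. Put $\ell=dq$, and define the good derivatives by $\partial_\mu=\ell_\mu\partial_t+\bar\partial_\mu$. Thus $\bar\partial_0=0$ and $\bar\partial_i=t^{-1}(L_{i0}+q\omega_i\partial_t)$. Since $|Z^Iq|\lesssim\langle q\rangle$ and $|Zf|\lesssim\varrho|\bar\partial f|+\langle q\rangle|\partial f|$ in $r\geq t/2$, we have there
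$$|\bar\partial f|_n\lesssim\min\Big(t^{-1}|f|_{n+1},\sum_{|I|\leq n}|\bar\partial Z^If|\Big)+\frac{\langle q\rangle}{\varrho}|\partial f|_n.\tag{2.1}$$

### 2.2. Estimates for the flat wave operator

Let $\Box=\eta^{\mu\nu}\partial_\mu\partial_\nu$. Using $x_\mu\partial_\nu=x_\nu\partial_\mu+L_{\mu\nu}$ twice gives $(r^2-t^2)\partial_\mu\partial_\nu f=x_\mu x_\nu\Box f+O(\varrho|\partial f|_1)$. Hence
$$|\Box f|\lesssim\frac{\langle q\rangle}{\varrho}|f|_2,\qquad\langle q\rangle|\partial^2f|\lesssim\varrho|\Box f|+|\partial f|_1.\tag{2.2}$$

**Lemma 2.1.** *Let $0<a<1$. Suppose $|U|\leq\langle r\rangle^{-7/4}$ and $|\partial U|\leq\langle r\rangle^{-9/4}$ at $t=1$, and*
$$|\Box U|\leq\varrho^{-2+a/2}\langle q\rangle^{-1}+\varrho^{-3+a}\quad\text{in }D_\sigma.$$
*Then $|U|\leq C_a\varrho^{-1+a}$ in $D_\sigma$.*

*Proof.* By Kirchhoff's formula, the data contribute $O(\varrho^{-1})$. The forward fundamental solution is positive, so we may replace the source by its radial majorant. The formula for radial solutions bounds its contribution by a multiple of
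$$\frac1r\int_{\max(1,|q|)}^{\varrho}\alpha\int_{-\alpha}^{\alpha}\big(\alpha^{-2+a/2}\langle\beta\rangle^{-1}+\alpha^{-3+a}\big)\,d\beta\,d\alpha\lesssim\frac1r\int_{|q|}^\varrho\alpha^{a-1}d\alpha\lesssim\varrho^{a-1}.\qquad\square$$

For the $L^2$ estimates, we use the weights
$$w=\begin{cases}1,&q\geq1,\\(2-q)^{5/2},&q<1,\end{cases}\qquad\mu=\begin{cases}\langle q\rangle^{-2/3}+t^{-1/2},&q\geq1,\\1,&q<1.\end{cases}$$

**Lemma 2.2.** *If $\Box U=f+\partial_\alpha Y^\alpha$ in $D_\sigma$, then*
$$\int_{D_\sigma}t^{-2}U^2\lesssim\big\|\big(U,\langle r\rangle\partial_tU,\langle r\rangle Y^0\big)|_{t=1}\big\|_{L^2}^2+\int_{D_\sigma}\big(wt\mu^{-2}f^2+|Y|^2\big).$$

*Proof.* Extend $f$ and $Y$ by zero, and solve $\partial_tU=V-Y^0$, $\partial_tV=\Delta U-f-\partial_iY^i$. This does not change $U$ in $D_\sigma$. The energy estimate in $L^2\times\dot H^{-1}$ bounds $\|U(t)\|_{L^2}$ by the data and $\int_1^t(\|f\|_{\dot H^{-1}}+\|Y\|_{L^2})\,dt'$.

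We have $\sup_r r\|\varphi(r\,\cdot)\|^2_{L^2(\mathbb S^2)}\lesssim\|\nabla\varphi\|^2_{L^2}$ and $\int_0^\infty r\mu^2(wt)^{-1}dr\lesssim1$. By duality, $\|f\|^2_{\dot H^{-1}}\lesssim\int wt\mu^{-2}f^2dx$. Hardy's inequality in $t$ finishes the proof. $\square$

Finally, for fixed $t$, any $r_0\geq0$, and $U$ decaying at infinity,
$$\int_{r\geq r_0}w\langle q\rangle^{-1-p}U^2dx\lesssim\int_{r\geq r_0}w\langle q\rangle^{1-p}|\partial_rU|^2dx,\qquad p=1,2.\tag{2.3}$$
This follows by integration by parts, since $\partial_r\big(r^2w(1+|q-1|)^{-p}\big)\gtrsim r^2w\langle q\rangle^{-1-p}$.

## 3. Gauge-fixed field equation

### 3.1. Massless and massive parts

The trace of (1.1) is $\Box_gR=m_0^2R$. Define
$$\Phi_0=\tfrac16Rg+\tfrac1{3m_0^2}\nabla^2R,\qquad\Phi_2=\mathrm{Ric}-\Phi_0.$$
If $m_0=\infty$, then $R=0$, and all terms with index $0$ are omitted below.

Equation (1.1) becomes $(\Box_g-m_2^2)\mathrm{Ric}=(m_0^2-m_2^2)\Phi_0+\mathrm{Riem}*\mathrm{Ric}$. Also, $[\Box_g,\nabla^2]R=\mathrm{Riem}*\nabla^2R+\nabla\mathrm{Ric}*\nabla R$. As $R$, $\mathrm{Ric}$, and $\nabla^2R$ are linear in $\Phi=(\Phi_0,\Phi_2)$, we conclude that
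$$(\Box_g-m_j^2)\Phi_j=\mathrm{Riem}*\Phi+\nabla\Phi*\nabla\Phi,\qquad j=0,2.\tag{3.1}$$

Write $g=\eta+h$, $H=g^{-1}-\eta^{-1}$, and $P=g^{\alpha\beta}\partial_\alpha\partial_\beta$. We impose the gauge condition
$$\Upsilon(g)_\mu:=g^{\alpha\beta}\big(\partial_\alpha g_{\beta\mu}-\tfrac12\partial_\mu g_{\alpha\beta}\big)=\Upsilon^0_\mu:=\eta^{\alpha\beta}\big(\partial_\alpha h^0_{\beta\mu}-\tfrac12\partial_\mu h^0_{\alpha\beta}\big),\tag{3.2}$$
and decompose
$$h=h^0+h^1,\qquad h^1=u+v_0+v_2,\qquad v_j=-2m_j^{-2}\Phi_j,\qquad v=(v_0,v_2).$$

Recall that $2\mathrm{Ric}=-Pg+2\partial_{(\mu}\Upsilon_{\nu)}+Q$, where $Q$ is a sum of contractions of $g^{-1}\otimes g^{-1}\otimes\partial h\otimes\partial h$. With $f^0=2\partial_{(\mu}\Upsilon^0_{\nu)}-Ph^0$, we obtain
$$\begin{aligned}Ph^1&=Q+f^0+m_0^2v_0+m_2^2v_2,\\(P-m_j^2)v_j&=\mathcal R_j,\\Pu&=Q+f^0-\mathcal R_0-\mathcal R_2.\end{aligned}\tag{3.3}$$
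By (3.1),
$$\mathcal R_j=v*\partial^2h+\partial v*\partial v+v*\partial h*\partial h+\Upsilon^\alpha\partial_\alpha v_j+4g^{\alpha\beta}\Gamma^\gamma_{\alpha(\mu}\partial_{|\beta|}(v_j)_{\nu)\gamma}.\tag{3.4}$$
Here and below, $*$ denotes a product whose coefficients are smooth functions of $h$, and also of $\omega$ when $r\geq t/2$.

The expression $2\partial_{(\mu}\Upsilon^0_{\nu)}-\Box h^0$ is twice the linearized Ricci tensor of $h^0$. It is therefore supported in $t/4\leq r\leq t/2$, and is $O(\epsilon_0t^{-3}\log2t)$ with all its $Z$-derivatives.

### 3.2. Leading order structure at null infinity

In $r\geq t/2$, we write $\mathsf G$ for any linear combination of $\bar\partial h^1$, $\partial h^0$, and $h*\partial h$, with coefficients as above. For a symmetric tensor $p$, let $p_{\ell\ell}$ be its contraction with $\ell\otimes\ell$, and put $\pi p=p-p_{00}\,\ell\otimes\ell$. Note that $h^0_{\ell\ell}=0$ and $\pi(\ell\otimes\ell)=0$.

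**Lemma 3.1.** *In $r\geq t/2$, the derivatives $\partial(h_{\ell\ell})$ are linear combinations of $\bar\partial h^1$, $r^{-1}h^1$, and $h*\partial h$. Moreover,*
$$Q=\ell\otimes\ell\,(\pi\partial_th*\pi\partial_th)+\mathsf G*\partial h.\tag{3.5}$$
*The last two terms of (3.4) have the form $\mathsf G*\partial v+\partial h*\bar\partial v$. For any $\psi$, we have $\partial_\alpha H^{\alpha\beta}\partial_\beta\psi=\mathsf G*\partial\psi+\partial h*\bar\partial\psi$.*

*Proof.* Put $B(p)_\mu=\ell^\nu p_{\mu\nu}-\frac12\ell_\mu\operatorname{tr}_\eta p$ and $\dot h=\partial_th$. By (3.2), $B(\dot h^1)$ is a combination of $\bar\partial h^1$ and $h*\partial h$. Contracting with $\ell$ gives the first claim. In particular, $B(\dot h)=\mathsf G$ and $\dot h_{\ell\ell}=\mathsf G$, which implies the last claim.

Modulo $\mathsf G*\partial h$, we may replace $g^{-1}$ by $\eta^{-1}$ and $\partial h$ by $\ell\otimes\dot h$ in $Q$. Whenever $\ell$ is contracted with $\dot h$, we may replace the result by $\frac12\ell\operatorname{tr}\dot h$. Since $\ell$ is null, only multiples of $\ell\otimes\ell\,|\dot h|_\eta^2$ and $\ell\otimes\ell\,(\operatorname{tr}\dot h)^2$ remain. Now $\operatorname{tr}\dot h=\operatorname{tr}\pi\dot h$ and $|\dot h|^2_\eta=|\pi\dot h|^2_\eta+2\dot h_{00}\dot h_{\ell\ell}$. This proves (3.5).

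Finally, $\Upsilon=\Upsilon^0=\mathsf G$, and $2\ell^\alpha\Gamma_{\gamma\alpha\mu}=\ell_\mu B(\dot h)_\gamma-\ell_\gamma B(\dot h)_\mu+\mathsf G=\mathsf G$. $\square$

### 3.3. The bootstrap assumption

Let $\nu=q/t$ in $q\geq1$ and $\nu=1$ in $q<1$. Put $\mathsf f_m[\psi]^2=\nu|\partial\psi|^2+|\bar\partial\psi|^2+m^2\psi^2$. With $N=N_0-5$ and a small constant $\theta>0$, define
$$E(\sigma)=\sum_{|I|\leq N}\int_{\Sigma_\sigma}w\Big(\mathsf f_0[Z^Iu]^2+\mathsf f_1[Z^Iv]^2+\theta^2t^{-2}\,\mathsf f_0[Z^I\partial h^1]^2\Big)dx.$$
By Appendix A, the solution exists for $1\leq t\leq3$, with weighted norms of size $O(\epsilon_0)$. Until §6.4, we assume that it exists in $D_{\sigma_*}$, where $\sigma_*\geq2$, and that
$$E(\sigma)\leq\epsilon^2\sigma^{2\delta}\quad(\sigma\leq\sigma_*),\qquad\epsilon=C_1\epsilon_0\leq\theta^2.\tag{3.6}$$

The constants are chosen in the order $c,\delta,N,\theta,C_1,\epsilon_0$, with $N$ and $C_1$ large and the others small. Implicit constants are independent of $\theta$, $C_1$, $\epsilon_0$, and $\sigma_*$. All estimates below are in $D_{\sigma_*}$.

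## 4. Background estimate

We write $f\prec b$ if
$$|f|_{N-C_0}\lesssim\epsilon\varrho^{C_0\delta}b$$
for a constant $C_0$ depending only on $c$. This constant will increase finitely many times. We choose $\delta$ and $N$ so that, for its final value, $C_0\delta\ll c$ and $N-C_0\gg n:=\lceil N/2\rceil+3$.

**Proposition 4.1.** *We have*
$$h\prec\varrho^{-1},\qquad\partial u\prec\varrho^{-1}\langle q\rangle^{-3/4},\qquad\partial^2u\prec\varrho^{-1}\langle q\rangle^{-3/2},\qquad v\prec\varrho^{-3/2}.$$
*Outside $\Omega$, we have $v\prec\varrho^{-9/4}$. In $W$, we have $\mathsf G,\bar\partial u\prec t^{-7/4}$ and $H_{\ell\ell}\prec t^{-5/4}$.*

*Proof. Step 1: Sobolev embedding.* On the hyperboloidal part of $\Sigma_\sigma$, the field $L_{i0}$ is $t$ times the coordinate derivative in $x^i$. For $\sigma\geq2$, Sobolev embedding on balls of radius comparable to $t$ gives
$$\partial u\prec t^{-1}q^{-1/2},\qquad v\prec t^{-3/2}\qquad(q\geq1).$$
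On the flat part, Sobolev embedding on shells of width one and integration from $r=\infty$ give
$$\partial u,\,v\prec\varrho^{-1}\langle q\rangle^{-5/4},\qquad u\prec\varrho^{-1}\langle q\rangle^{-3/4}\qquad(q\leq1).\tag{4.1}$$
For $t\leq3$, these bounds hold without the factor $\varrho^{C_0\delta}$, by the local theory. Integrating inwards from $q=1$ gives $h\prec\varrho^{-1}\langle q\rangle^{1/2}$.

*Step 2: the massless part.* If $\partial^2u\prec b$, then (3.3) gives $\Box u\prec\varrho^{-2}\langle q\rangle^{-1}+\varrho^{-1}\langle q\rangle^{1/2}b$. By (2.2), therefore,
$$\partial^2u\prec\varrho^{-1}\langle q\rangle^{-3/2}+\langle q\rangle^{-1/2}b.$$
Starting from $b=\varrho^{-1}\langle q\rangle^{-1/2}$, two applications prove the claim for $\partial^2u$. Then $\Box u\prec\varrho^{-2}\langle q\rangle^{-1}$, and Lemma 2.1 gives $u\prec\varrho^{-1}$.

For $q\geq2$, apply Taylor's formula on past-directed causal segments of length $q^{3/4}/4$, in four independent directions. This interpolates between the bounds for $u$ and $\partial^2u$, and proves the claim for $\partial u$.

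*Step 3: the massive part.* We have $m_j^2v_j=\Box v_j+H^{\alpha\beta}\partial_\alpha\partial_\beta v_j-\mathcal R_j$. The last two terms are linear in $v,\partial v,\partial^2v$, with coefficients $\prec\varrho^{-1}$. By (2.2), $v\prec b$ thus implies $v\prec\langle q\rangle\varrho^{-1}b$. We apply this twice in $q\leq1$, and $\lceil1/c\rceil$ times in $\{q\geq1\}\setminus\Omega$. This gives $v\prec\varrho^{-9/4}$ outside $\Omega$.

*Step 4: the good components.* The region $\{|q|\leq t^{1/3},\ r\geq t/2\}$ has bounded intersection with $\Omega$. There, (2.1) and the previous steps give $\bar\partial u,\mathsf G\prec t^{-7/4}$. By Lemma 3.1, also $\partial(h_{\ell\ell})\prec t^{-7/4}$. We integrate from $q=-t^{1/3}$, where $h^1\prec t^{-5/4}$ by (4.1). Since $H_{\ell\ell}=-h_{\ell\ell}+h*h$, this proves the last claim. $\square$

## 5. Sharp decay

### 5.1. Estimate near null infinity

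**Lemma 5.1.** *In $W$, we have $|\pi\partial_th|_n\lesssim\epsilon t^{-1}\langle q\rangle^{-2/3}$.*

*Proof.* In $W$,
$$H^{\alpha\beta}\partial_\alpha\partial_\beta=H_{\ell\ell}\partial_t^2+H*\bar\partial\partial.\tag{5.1}$$
Hence (3.3), (3.5), and Proposition 4.1 give
$$\Box u-\ell\otimes\ell\,(\pi\partial_th*\pi\partial_th)\prec t^{-9/4}.\tag{5.2}$$
The projection $\pi$ annihilates the quadratic term, and $[\Box,\pi]u\prec t^{-3}$. So for $U=Z^I\pi u$ with $|I|\leq n$,
$$(\partial_t+\partial_r)(\partial_t-\partial_r)(rU)=-r\Box U+r^{-1}\Delta_{\mathbb S^2}U=O(\epsilon t^{-9/8}\langle q\rangle^{-1}).$$
An outgoing ray enters $W$ at $t=\langle q\rangle^{10}$. There $|\partial(rU)|\lesssim\epsilon t^{C_0\delta}\langle q\rangle^{-3/4}\lesssim\epsilon\langle q\rangle^{-2/3}$. Integrating along the ray gives $|(\partial_t-\partial_r)(rU)|\lesssim\epsilon\langle q\rangle^{-2/3}$. The contributions of $\bar\partial U$, $U/r$, $\partial h^0$, and $\partial v$ decay faster than required. $\square$

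### 5.2. Estimate near timelike infinity

In $q\geq1$, let $T=s^{-1}x^\alpha\partial_\alpha$. This is differentiation in $s$ along rays from the origin, and it commutes with the Lorentz fields. We have
$$\partial_\mu=(\partial_\mu s)T-s^{-2}x^\alpha L_{\alpha\mu},\qquad\Box=-T^2-\tfrac3sT+s^{-2}\Delta_{\mathbb H^3},\tag{5.3}$$
where $\Delta_{\mathbb H^3}$ is a quadratic polynomial in the Lorentz fields, $|\partial s|\lesssim t/s$, and $T\partial_\mu s=0$.

Set $\kappa=\delta/(4N)$. We write $L^I$ for a product of Lorentz fields.

**Lemma 5.2.** *For $|I|\leq n$, we have $|L^Ih|\lesssim\epsilon\varrho^{-1+\kappa}$. In $\Omega$, we have $|Z^Iv|\lesssim\epsilon t^{-3/2+\kappa}$ and $|\partial^Iv|\lesssim\epsilon t^{-3/2}$.*

*Proof.* For $0\leq l\leq n$, let $\kappa_l=2^{l-n}\kappa$. Put $\kappa_0'=0$, and $\kappa'_l=\kappa_l$ for $l\geq1$. With $\Psi_I=t^{3/2}Z^Iv$, define
$$U_l=\sup\,\varrho^{1-\kappa_l}\sum_{|I|\leq l}|L^Ih|,\qquad V_l=\sup_\Omega\,t^{-\kappa_l'}\sum_I\big(|\Psi_I|+|T\Psi_I|\big).$$
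The second sum runs over products of at most $n+2$ fields, at most $l$ of which are Lorentz fields. Both quantities are finite, by (4.1) and the compactness of $\Omega\cap D_{\sigma_*}$.

*The massive part.* In $\Omega$, we have $\partial h\prec t^{-3/2}$ and $\mathcal R_j\prec t^{-3}$. Put $\beta=1-H^{\mu\nu}\partial_\mu s\,\partial_\nu s$. Then $\beta\sim1$ and $|T\beta||T\Psi_I|\lesssim\epsilon s^{-5/4}$. By (5.3), the components of $\Psi_I$ satisfy
$$\beta T^2\Psi_I+m_j^2\Psi_I=-t^{3/2}[P,Z^I]v_j+O(\epsilon s^{-5/4}).$$

The commutator is a sum of terms $Z^JH\,\partial^2Z^{I'}v_j$ with $|I'|<|I|$. Those in which $Z^J$ contains a translation are $\prec t^{-3}$, and so are those coming from the nonlinear part of $H$. In each remaining term, $Z^J$ consists of $i$ Lorentz fields and $Z^{I'}$ contains $i'$ Lorentz fields, where $i+i'\leq l$ and $i'<l$.

We apply (5.3) to one of the two derivatives in these terms. This gives
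$$\Big|T\big(\beta(T\Psi_I)^2+m_j^2\Psi_I^2\big)^{1/2}\Big|\lesssim\epsilon s^{-5/4}+s^{-1}t^{\kappa_l}\sum_{i+i'\leq l,\ i'<l}U_iV_{i'}.$$
Where a ray enters $\Omega$, we have $|\Psi_I|+|T\Psi_I|\lesssim\epsilon$ by Proposition 4.1. Since $ds/s=dt/t$ along the ray, integration yields
$$V_l\lesssim\epsilon+\sum_{i+i'\leq l,\ i'<l}U_iV_{i'}.\tag{5.4}$$

*The massless part.* We claim that for $|I|\leq l$,
$$|\Box L^Iu|\lesssim\epsilon\varrho^{-2}\langle q\rangle^{-1}\log2\varrho+\varrho^{-3+\kappa'_l}\sum_{i+i'\leq l}V_iV_{i'}.\tag{5.5}$$
In $W$, this follows from (5.2) and Lemma 5.1. Outside $W$, insert $h=h^0+u+v_0+v_2$ into (3.3). The terms quadratic in $v$ and its derivatives are bounded in $\Omega$ by the last term of (5.5). The term $f^0$ contributes $O(\epsilon\varrho^{-3}\log2\varrho)$. All other terms are $\prec\varrho^{-2}\langle q\rangle^{-5/4}$, which suffices because $\langle q\rangle\gtrsim\varrho^{1/10}$.

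Lemma 2.1 now gives $U_l\lesssim\epsilon+\sum_{i+i'\leq l}V_iV_{i'}$. By (5.4), $V_0\lesssim\epsilon$, and hence $U_0\lesssim\epsilon$. Inductively, $U_l+V_l\lesssim\epsilon+\epsilon(U_l+V_l)$, so $U_l+V_l\lesssim\epsilon$. $\square$

## 6. Proof of global stability

### 6.1. Nonlinear terms at top order

Put $\lambda=\sigma_*^{-2\kappa}$, so that $\lambda\leq t^{-\kappa}$ in $D_{\sigma_*}$. *From now on, each Lorentz field in $Z^I$ and in $|\cdot|_j$ is multiplied by $\lambda$.* The commutation relations and (2.1) are uniform in $\lambda\leq1$. The resulting energy $E_\lambda$ satisfies
$$E\leq\lambda^{-2N}E_\lambda=\sigma_*^\delta E_\lambda.\tag{6.1}$$

The rescaling absorbs the losses in Lemma 5.2. Together with Proposition 4.1 and Lemma 5.1, we obtain
$$\begin{aligned}&|v|_n\lesssim\epsilon\varrho^{-3/2}\leq\epsilon\mu t^{-1},\qquad\langle q\rangle^{1/2}\big(|\partial h|_n+|\partial u|_n\big)\lesssim\epsilon\mu t^{-1/2}&&\text{everywhere},\\&|\partial h|_n+|\partial u|_n\lesssim\epsilon\mu t^{-1},\qquad\lambda|H|+\textstyle\sum_{1\leq|J|\leq n}|Z^JH|\lesssim\epsilon t^{-1}&&\text{outside }W,\\&|\pi\partial_th|_n+|\mathsf G|_n+|\bar\partial u|_n\lesssim\epsilon\mu t^{-1}&&\text{in }W.\end{aligned}\tag{6.2}$$

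To measure the top order derivatives, let $\mathsf e_m[\psi]=t^{-1/2}|\partial\psi|+\langle q\rangle^{-1/2}(|\bar\partial\psi|+m|\psi|)$, and set
$$\begin{aligned}\mathbf e&=\sum_{|I|\leq N}\Big(\mathsf e_0[Z^Iu]+\mathsf e_1[Z^Iv]+\theta t^{-1}\mathsf e_0[Z^I\partial h^1]\Big),\\\mathbf b&=\epsilon_0\big(\varrho^{-4}+\varrho^{-3}1_{r\leq t}\big)\log^22\varrho,\\\mathbf d&=\mathbf e+\big(t^{-1/2}\langle q\rangle^{-1}+t^{-1}1_{q\geq1}\big)|u|_N+1_W\langle q\rangle^{-3/2}|h_{\ell\ell}|_N+\theta^{-1}t^{1/2}\mu^{-1}\mathbf b.\end{aligned}$$
Write $|f|_*=|f|_N+\theta t^{-1}|\partial f|_N$. By these definitions and (2.1),
$$\begin{aligned}&|\partial h^1|_*+|\partial(u,v)|_N\lesssim t^{1/2}\mathbf d,\qquad|v|_N\lesssim\langle q\rangle^{1/2}\mathbf d,\qquad|h^1|_*\lesssim t^{1/2}\langle q\rangle\mathbf d&&\text{everywhere},\\&|h^1|_*\lesssim t\,\mathbf d&&\text{in }q\geq1,\\&|\bar\partial h^1|_*+|\bar\partial(u,v)|_N\lesssim\langle q\rangle^{1/2}\mathbf d,\qquad|h_{\ell\ell}|_*\lesssim\langle q\rangle^{3/2}\mathbf d&&\text{in }W.\end{aligned}\tag{6.3}$$

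Let $\mathcal D_{I,j}=v*\partial^2Z^Ih^1$ denote the first term of (3.4) with $\partial^2h$ replaced by $\partial^2Z^Ih^1$. This is the term which loses a derivative.

**Lemma 6.1.** *For $|I|\leq N$,*
$$|Q|_*+|f^0|_*+|Z^I\mathcal R_j-\mathcal D_{I,j}|+|\partial_\alpha H^{\alpha\beta}\partial_\beta u|_N\lesssim\theta\mu t^{-1/2}\mathbf d,\tag{6.4}$$
$$|[P,Z^I](u,v)|+\theta t^{-1}|[P,Z^I\partial]h^1|\lesssim\theta t^{-1/2}\mathbf d.\tag{6.5}$$

*Proof.* We expand by the Leibniz and chain rules, and split $h=h^0+h^1$ in each factor. Factors coming from $h^0$ satisfy the pointwise bounds at every order. Products containing only such factors are $O(\mathbf b)$, as is the linear part of $f^0$, and $\mathbf b\leq\theta\mu t^{-1/2}\mathbf d$.

In any other product, the *top factor* is the most differentiated one among those not coming from $h^0$. We bound it by (6.3). The remaining factors are bounded by (6.2) or Proposition 4.1.

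Consider (6.4). Products of three or more factors, and the rest of $f^0$, are $O(\epsilon t^{-1}\mathbf d)$ by Proposition 4.1. This suffices since $\mu\geq t^{-1/2}$. For the quadratic terms, we first apply Lemma 3.1 if we are in $W$. There are then two cases.

- The top factor comes from $v$, or from a good derivative in $W$. It is $O(\langle q\rangle^{1/2}\mathbf d)$, and the other factor is $O(\epsilon\mu t^{-1/2}\langle q\rangle^{-1/2})$.
- The top factor comes from $\partial h^1$, $\partial u$, or $\partial v$. It is $O(t^{1/2}\mathbf d)$, and the other factor is $O(\epsilon\mu t^{-1})$.

In $Z^I(v*\partial^2h)-\mathcal D_{I,j}$, the factor $\partial^2h^1$ carries at most $N-1$ fields, so it falls under the second case when it is the top factor. This proves (6.4).

For (6.5), let $\psi$ stand for $u$, $v$, or $h^1$. In $W$, we commute with (5.1). The result is at most a multiple of
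$$\big(t^{1/2}|H_{\ell\ell}|_n+\langle q\rangle^{3/2}|\partial^2\psi|_n+\langle q\rangle^{1/2}|H|_n+t^{1/2}\langle q\rangle|\bar\partial\partial\psi|_n\big)\mathbf d\lesssim\epsilon t^{-3/4+C_0\delta}\mathbf d.$$

Outside $W$, each term has the form $Z^JH\,\partial^2Z^{I'}\psi$ with $|J|\geq1$, or $\lambda H\,\partial^2Z^{I'}\psi$. If $\psi$ is the top factor, (6.2) gives the claim. Otherwise we need to bound $|h^1|_*(|\partial^2u|_n+|v|_n)$. The first part is
$$O\big(\epsilon t^{1/2}\varrho^{-1+C_0\delta}\langle q\rangle^{-1/2}\mathbf d\big)=O(\epsilon t^{-1/2}\mathbf d).$$
For the second part, we use $|h^1|_*\lesssim t\mathbf d$ and $|v|_n\lesssim\epsilon t^{-3/2}$ in $\Omega$, and $v\prec\varrho^{-9/4}$ outside $\Omega$. $\square$

### 6.2. The undifferentiated metric

Put $\mathcal M(\sigma)=\int_{D_\sigma}w\,\mathbf d^2$.

**Lemma 6.2.** *We have $\mathcal M(\sigma)\lesssim\int_{D_\sigma}w\,\mathbf e^2+\theta^{-2}\epsilon_0^2\log^52\sigma$.*

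*Proof.* Direct integration gives $\int_{D_\sigma}wt\mu^{-2}\mathbf b^2\lesssim\epsilon_0^2\log^52\sigma$. Each slice of $D_\sigma$ at fixed $t$ has the form $\{r\geq r_0\}$. So (2.3) with $p=1$ controls the term $t^{-1/2}\langle q\rangle^{-1}|u|_N$.

In $r\geq t/2$, Lemma 3.1 gives
$$|\partial(h_{\ell\ell})|_N\lesssim\langle q\rangle^{1/2}\big(\mathbf e+t^{-1/2}\langle q\rangle^{-1}|u|_N+\epsilon\mathbf d\big)+\epsilon_0\varrho^{-3}\log^22\varrho.$$
Hence (2.3) with $p=2$ controls the term containing $h_{\ell\ell}$, up to $\epsilon^2\mathcal M$.

For the remaining term, write
$$\Box u=-\partial_\alpha(H^{\alpha\beta}\partial_\beta u)+\partial_\alpha H^{\alpha\beta}\partial_\beta u+Q+f^0-\mathcal R_0-\mathcal R_2.$$
Apply $Z^I$, and note that $\mathcal D_{I,j}=\partial(v*\partial Z^Ih^1)+O(\epsilon t^{-1}\mathbf d)$. By (6.4), we get $\Box Z^Iu=f+\partial_\alpha Y^\alpha$, where
$$|f|\lesssim\theta\mu t^{-1/2}\mathbf d,\qquad|Y|\lesssim|H*\partial u|_N+|v||\partial h^1|_N\lesssim\epsilon\mathbf d.$$
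Lemma 2.2 gives $\int_{D_\sigma}t^{-2}|u|_N^2\lesssim\epsilon_0^2+\theta^2\mathcal M$. For small $\theta$, the multiples of $\mathcal M$ can be absorbed. $\square$

### 6.3. Removal of the derivative loss

Let $\tilde\Omega=\{s\geq10,\ t\leq3s^{1+c}\}\subset\{q>1\}$. Let $\chi$ be a product of smooth cutoffs in $s$ and $t/s^{1+c}$, which equals $1$ on $\Omega\cap\{s\geq30\}$ and is supported in $\{s\geq20,\ t\leq2s^{1+c}\}$. Choose a similar cutoff $\tilde\chi$, supported in $\tilde\Omega$ and equal to $1$ near $\operatorname{supp}\chi$. In this subsection, $\|\cdot\|$ is the norm of $L^2(\Sigma_s\cap\tilde\Omega,dx)$.

**Lemma 6.3.** *Let $a$ be a component of $v_j$, and let $U$ be a component of $Z^Ih^1$, where $|I|\leq N$. For any indices $\alpha,\beta$, there is a function $z$ supported in $\operatorname{supp}\chi$ such that*
$$\|Pz-\chi a\,\partial_\alpha\partial_\beta U\|+\|z\|+s^{-1}\|\partial z\|\lesssim\theta s^{-7/8}\|\mathbf d\|,\tag{6.6}$$
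$$\|z\|+\|\partial z\|\lesssim\theta E_\lambda(s)^{1/2}.\tag{6.7}$$

*Proof.* We use the coordinates $(s,x)$. Let $\nabla_i=t^{-1}L_{i0}$ be the $x^i$-derivative at fixed $s$, so that $T=\partial_s+s^{-1}x\cdot\nabla$. We write $A\lessapprox B$ for $A\lesssim s^{Cc}B$, with $C$ an absolute constant. The factors $\varrho^{C_0\delta}$ and $t/s$ are thus negligible for $\lessapprox$. The constant $c$ is fixed so that the total loss below is at most $s^{1/8}$.

*Step 1: operators with slowly varying symbols.* Call a function *slow* if it is $\lessapprox1$, and its $(s,x)$-derivatives of positive order, up to a fixed large order, are $\lessapprox s^{-1}$. Slow symbols of order zero in $\xi\in\mathbb R^3$ are defined likewise. The cutoffs, $x/s$, $t/s$, and $H$ are slow. We cut off all coefficients outside a slight enlargement of $\tilde\Omega$.

Let $B$ be the left quantization in $x$ of a slow symbol, and let $f$ be slow. The standard boundedness and composition theorems [Hö, §18.1] involve only finitely many seminorms. They give the following bounds for operator norms on $L^2$:
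$$\|B\|\lessapprox1,\qquad\|[T,B]\|+\|[\nabla,B]\|+\|[f,B]\nabla\|\lessapprox s^{-1}.\tag{6.8}$$

Put $p^{kl}=\delta^{kl}+x^kx^l/s^2$. Then $\Box=-T^2+p^{kl}\nabla_k\nabla_l$, up to first order terms with coefficients $\lessapprox s^{-1}$. After division by a slow function close to $1$, the operator $P$ equals $-T^2$ plus slow multiples of $\nabla T$ and $\nabla\nabla$, up to first order terms of the same kind. Therefore (6.8) implies
$$\|PBy\|\lessapprox\|Py\|+s^{-1}\big(\|y\|+\|\partial y\|\big)\tag{6.9}$$
for $y$ supported in $\tilde\Omega$.

*Step 2: a primitive of $\partial_\alpha\partial_\beta U$ along $T$.* Let $U'=\tilde\chi U$ and
$$\mathsf N=\|\partial U'\|+\|\Box U'\|+\|P\partial U'\|+s^{-1}\|\partial^2U'\|.$$
The first equation in (3.3) and Lemma 6.1 give $|PU|+|P\partial U|\lesssim t^{1/2}\mathbf d$. By (6.3), we also have $|U|\lesssim t\mathbf d$, $|\partial U|\lesssim t^{1/2}\mathbf d$, and $|\partial^2U|\lesssim\theta^{-1}t^{3/2}\mathbf d$. Since $|H|\lessapprox s^{-1}$, it follows that
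$$\mathsf N\lessapprox\theta^{-1}s^{1/2}\|\mathbf d\|.\tag{6.10}$$

Write $\equiv$ for equality up to an error of norm $\lessapprox\mathsf N$. Let $B_{ij}$ have the slow symbol $\chi\,\xi_i\xi_j/(1+p^{kl}\xi_k\xi_l)$. Then
$$\chi\nabla_i\nabla_j=p^{kl}B_{ij}\nabla_k\nabla_l-B_{ij},\qquad\|B_{ij}U'\|\lessapprox\|\nabla U'\|.$$
Using (6.8) and the form of $\Box$, we find
$$\chi\nabla_i\nabla_jU'\equiv B_{ij}\,p^{kl}\nabla_k\nabla_lU'\equiv B_{ij}T^2U'\equiv T(B_{ij}TU').$$

Up to first order terms, $\partial_\alpha\partial_\beta U'$ is a slow linear combination of the $T\partial_\gamma U'$ and the $\nabla_i\nabla_jU'$. Hence there are operators $B^\gamma$, with slow symbols supported in $\operatorname{supp}\chi$, such that $b=B^\gamma\partial_\gamma U'$ satisfies
$$Tb\equiv\chi\,\partial_\alpha\partial_\beta U,\qquad\|b\|+s^{-1}\|\partial b\|+\|Pb\|\lessapprox\mathsf N.\tag{6.11}$$
The bound on $Pb$ follows from (6.9).

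*Step 3: the normal form.* By Proposition 4.1 and (5.3), we have $|T^2a+m_j^2a|\lessapprox\epsilon s^{-5/2}$. So $A=Ta/(2m_j^2)$ satisfies
$$|A|+|\partial A|+|PA|\lessapprox\epsilon s^{-3/2},\qquad|2TA+a|+|\nabla A|\lessapprox\epsilon s^{-5/2}.$$
Set $z=Ab$. Then
$$Pz=-2\,TA\,Tb+2p^{kl}\nabla_kA\,\nabla_lb+2H^{\gamma\gamma'}\partial_\gamma A\,\partial_{\gamma'}b+A\,Pb+b\,PA.$$
By (6.11), the left side of (6.6) is $\lessapprox\epsilon s^{-3/2}\mathsf N$. Now (6.10) and $\epsilon\leq\theta^2$ give (6.6).

Finally, Hardy's inequality on $\Sigma_s\cong\mathbb R^3$ gives $\|U/r\|\lesssim E_\lambda^{1/2}$. Therefore
$$\|z\|+\|\partial z\|\lessapprox\epsilon s^{-3/2}\big(\|\partial U'\|+\|\partial^2U'\|\big)\lessapprox\epsilon\theta^{-1}s^{-1/2}E_\lambda^{1/2},$$
which proves (6.7). $\square$

### 6.4. The energy estimate

**Lemma 6.4.** *Suppose $(P-m^2)\psi=f$, where $m\in\{0,m_0,m_2\}$. Let $\tilde w=w$ or $\tilde w=t^{-2}w$. Then*
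$$\begin{aligned}\int_{\Sigma_\sigma}\tilde w\,\mathsf f_m[\psi]^2dx&+\int_{D_\sigma\cap\{q<1\}}\frac{\tilde w}{\langle q\rangle}\big(|\bar\partial\psi|^2+m^2\psi^2\big)\\&\lesssim\int_{\Sigma_1}\tilde w\,\mathsf f_m[\psi]^2dx+\int_{D_\sigma}\tilde w\big(\epsilon\,\mathsf e_m[\psi]^2+|f||\partial\psi|\big).\end{aligned}$$

*Proof.* The current
$$J^\alpha=-g^{\alpha\beta}\partial_\beta\psi\,\partial_t\psi+\tfrac12\delta^\alpha_0\big(g^{\beta\gamma}\partial_\beta\psi\,\partial_\gamma\psi+m^2\psi^2\big)$$
has divergence
$$-f\partial_t\psi-\partial_\alpha H^{\alpha\beta}\partial_\beta\psi\,\partial_t\psi+\tfrac12\partial_tH^{\alpha\beta}\partial_\alpha\psi\,\partial_\beta\psi.$$
The last two terms are $O(\epsilon\,\mathsf e_m[\psi]^2)$, by (6.2) and Lemma 3.1.

On the hyperboloid, we use the conormal $\mathbf n=\ell+(q/t)\,dr$. For $H=0$,
$$2\ell_\alpha J^\alpha=|\bar\partial\psi|^2+m^2\psi^2,\qquad2\mathbf n_\alpha J^\alpha=\tfrac{s^2}{t^2}(\partial_t\psi)^2+\sum_i(t^{-1}L_{i0}\psi)^2+m^2\psi^2\sim\mathsf f_m[\psi]^2.$$
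In both expressions, $H$ contributes $O(\epsilon\langle q\rangle\mathsf e_m[\psi]^2)$. Indeed, $|H|\lesssim\epsilon\langle q\rangle/t$ outside $W$, while $|H_{\ell\ell}|\lesssim\epsilon/t$ and $|H|\lesssim\epsilon t^{-1/2}$ in $W$. In $q\geq1$, this contribution is $O(\epsilon\,\mathsf f_m[\psi]^2)$. The same bounds show that $\Sigma_\sigma$ is spacelike for $g$.

Lastly, $J^0\sim|\partial\psi|^2+m^2\psi^2$. We integrate $\partial_\alpha(\tilde wJ^\alpha)$ over $D_\sigma$. The derivative of $t^{-2}$ has a favorable sign, and $-\partial_qw\sim w/\langle q\rangle$ in $q<1$. $\square$

*Proof of Theorem 1.1.* Consider the terms $\mathcal D_{I,j}$. We have $(1-\chi)v\prec\varrho^{-9/4}$, $h*v\prec\varrho^{-5/2}$, and $|\partial^2Z^Ih^1|\lesssim\theta^{-1}t^{3/2}\mathbf d$. So, up to $O(\theta t^{-1/2}\mathbf d)$, each $\mathcal D_{I,j}$ is a linear combination with constant coefficients of the expressions $\chi a\,\partial_\alpha\partial_\beta U$ in Lemma 6.3. Let $z_{I,j}$ be the corresponding combination of the functions $z$.

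We apply Lemma 6.4 with weight $w$ to
$$Z^Iv_j-z_{I,j}\qquad\text{and}\qquad Z^Iu+z_{I,0}+z_{I,2},$$
and with weight $t^{-2}w$ to $\theta Z^I\partial h^1$. The sources are estimated by (3.3), Lemma 6.1, and (6.6). In using (6.6), we note that $dt\,dx=(s/t)\,ds\,dx$, with $s/t\gtrsim s^{-c}$ in $\tilde\Omega$. The linear source in the equation for $h^1$ satisfies $\theta t^{-1}|Z^I\partial v|\lesssim\theta t^{-1/2}\mathbf d$. Thus all spacetime errors are $O(\theta\mathcal M)$.

By (6.7), we may remove the $z_{I,j}$ from the fluxes. Let $\mathcal G(\sigma)$ be the sum of the spacetime integrals on the left in Lemma 6.4. We have shown that
$$E_\lambda(\sigma)+\mathcal G(\sigma)\lesssim\epsilon_0^2+\theta\mathcal M(\sigma).$$

At fixed $x$, we have $dt\sim q\,ds/s$ in $q\geq1$, and $dt\sim t\,ds/s$ in $q<1$. Hence
$$\int_{D_\sigma}w\,\mathbf e^2\lesssim\int_1^\sigma E_\lambda(s)\frac{ds}{s}+\mathcal G(\sigma).$$
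For small $\theta$, Lemma 6.2 and Grönwall's inequality now give
$$E_\lambda(\sigma)\leq C\theta^{-1}\epsilon_0^2\,\sigma^{C\theta}\log^52\sigma.$$
Fix $\theta$ with $C\theta<\delta/2$. By (6.1), $E(\sigma_*)\leq C'\epsilon_0^2\sigma_*^{2\delta}$, with $C'$ independent of $C_1$ and $\sigma_*$. For large $C_1$, this improves (3.6) by a factor of $2$. The continuation statement in Appendix A shows that the solution is global.

The bound on $\mathrm{Ric}=-\frac12\sum m_j^2v_j$ in (1.4) follows from Proposition 4.1 and Lemma 5.2. The bound on $h$ follows from (5.5) with $l=0$ and Lemma 2.1.

It remains to prove completeness. Let $x(\cdot)$ be a future inextendible causal geodesic. The velocity $V=dx/dt$ is bounded, so $t\to\infty$ along it. The quantity $p=-g(\dot x,\partial_t)$ is comparable to $\dot t$, and the geodesic equation gives
$$\Big|\frac{d\log p}{dt}\Big|\lesssim|\partial_th(V,V)|\lesssim\frac{\epsilon}{t}+1_W\,\epsilon t^{-1+C_0\delta}\Big|\frac{dq}{dt}\Big|.$$
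Here we used $\partial_th=\pi\partial_th+\partial_th_{00}\,\ell\otimes\ell$ and Lemma 5.1.

Causality implies $dq/dt\geq-Ct^{-1/2}$. Therefore, between the first and last visits to $W$ during $\tau\leq t\leq2\tau$, the total variation of $q$ is $O(\tau^{1/2})$. Summing over dyadic $\tau$ shows that the last term above is integrable. Hence $\dot t\lesssim t^{C\epsilon}$, and the affine length $\int dt/\dot t$ is infinite. $\square$

## 7. Solutions with negative mass

*Proof of Theorem 1.2.* Let $n$ be the unit normal, let $\tau$ be a symmetric 2-tensor on $\mathbb R^3$, and put $e=\operatorname{tr}_\gamma\tau$. We take $k=0$. Let $S_0$ have tangential part $\tau$, normal part $S_0(n,n)=e$, and no mixed part. Let $S_1$ have only the mixed part $S_1(n,\cdot)=\operatorname{div}\tau$. Both tensors are trace-free.

In the notation of Appendix A, the momentum constraint and $V=0$ hold. The tangential part of $\nabla_nV$ vanishes by time symmetry. The Hamiltonian constraint is $R_\gamma=2e$.

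By the Gauss equation, $F_{ij}:=R_{ninj}=(\mathrm{Ric}_\gamma-\tau)_{ij}$. The $(n,n)$ component of the field equation and the constraint $\nabla_nV_n=0$ read, respectively,
$$\nabla_n^2S_{nn}=\Delta e-m_2^2e+2\langle F,\tau\rangle+\tfrac12(e^2+|\tau|^2),\qquad\nabla_n^2S_{nn}=\operatorname{div}\operatorname{div}\tau+e^2+\langle F,\tau\rangle.$$
Thus the constraints reduce to
$$R_\gamma=2e,\qquad\operatorname{div}\operatorname{div}\tau-\Delta e+m_2^2e=\langle\mathrm{Ric}_\gamma,\tau\rangle-\tfrac12|\tau|^2-\tfrac12e^2.\tag{7.1}$$

Let $\tau^0$ be the Euclidean symmetric gradient of a nonzero, compactly supported, divergence-free vector field. Then $\operatorname{tr}\tau^0=0$ and $\operatorname{div}\operatorname{div}\tau^0=0$. For small $\alpha$, we seek
$$\gamma=(1+a)^4dx^2,\qquad\tau=\alpha\tau^0+f\gamma.$$
The linearization of (7.1) in $(a,f)$ at zero is $(-8\Delta a-6f,\ -2\Delta f+3m_2^2f)$.

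Fix $j$ large and $b>0$ small. Consider pairs with $f\in\exp(-b\langle r\rangle)H^{j+2}$ and $\Delta a\in\exp(-b\langle r\rangle)H^j$, where $a\to0$ at infinity. The linearization is an isomorphism from this space onto $(\exp(-b\langle r\rangle)H^j)^2$. The implicit function theorem gives a solution $(a,f)=O(\alpha^2)$, which is smooth by elliptic regularity.

We have $a=M/(2r)+O(r^{-2})$, with the corresponding bounds for derivatives. Integrating the two equations in (7.1) gives
$$16\pi M=6\int f\,dx+O(\alpha^3)=-\frac{\alpha^2}{m_2^2}\int|\tau^0|^2dx+O(\alpha^3)<0.$$

Finally, use $r+M+2M\log r$ as the radial coordinate for large $r$. Then $\gamma-\gamma_M=O(\alpha^2r^{-2}\log^2r)$, again with derivatives. So (1.3) holds with $\epsilon_0=O(\alpha)$. We apply Theorem 1.1 and reflect in time. $\square$

## Appendix A. The initial value problem

We recall the reduction of Noakes [No], in a form adapted to (3.2). The unknowns are $g$, a symmetric tensor $S$, and a function $\phi$. Put $\Xi=\Upsilon(g)-\Upsilon^0$ and $\hat S=S-\frac12g\operatorname{tr}S$. The reduced system is
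$$\mathrm{Ric}(g)-\nabla_{(\mu}\Xi_{\nu)}=S,\qquad\Box_g\phi+\Xi^\alpha\partial_\alpha\phi=m_0^2\phi,\tag{A.1}$$
$$(\Box_g-m_2^2)\hat S+\zeta(g\Box_g-\nabla^2)\phi+\mathcal N=0.\tag{A.2}$$
Here $\mathcal N$ is the sum of the last three terms of (1.1), with $\mathrm{Ric}$ and $R$ replaced by $S$ and $\operatorname{tr}S$. If $m_0=\infty$, we set $\phi=0$ and require $S_0$ and $S_1$ to be trace-free.

Differentiate the equation for $g$ once and the equation for $\phi$ twice. The result is a quasilinear wave system for $(g,\partial g,S,\phi,\partial\phi,\partial^2\phi)$ with scalar principal part $P$, so the standard local theory applies.

At $t=1$, we take $g=(-1+h^0_{00})dt^2+\gamma$. We determine $\partial_tg_{ij}$ from $k$, and $\partial_tg_{0\mu}$ from $\Xi=0$. The Cauchy data of $S$ are $(S_0,S_1)$, and those of $\phi$ are their traces.

Let $V=\operatorname{div}\hat S$. The *constraint equations* are the Gauss–Codazzi equations with Einstein tensor $\hat S$, together with
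$$V=0,\qquad\nabla_nV=0.$$
In the last equation, the curvature is computed from $(\gamma,k)$ and $\mathrm{Ric}=S$. The second normal derivatives of $S$ and $\phi$ are computed from (A.1)–(A.2) with $\Xi=0$. These conditions are necessary for the data to come from a solution of (1.1).

To see that they are sufficient, put $d=\phi-\operatorname{tr}S$. The contracted Bianchi identity and the trace of (A.2) give
$$\Box_g\Xi=-2V+O(\Xi),\qquad\Box_gd=O(d,\Xi,\nabla\Xi),$$
where $O$ denotes a linear expression with smooth coefficients.

The left side of (1.1) is divergence-free for every metric, since it is the variation of an invariant action. Subtract it from (A.2) and take the divergence. Using $\operatorname{div}(g\Box_gf-\nabla^2f)=-\mathrm{Ric}(\nabla f)$, we obtain
$$\Box_gV=O(\Xi,\nabla\Xi,\nabla^2\Xi,\nabla d).$$
Thus $(\Xi,\nabla\Xi,V,d)$ solves a homogeneous linear wave system.

The Gauss–Codazzi equations imply $\nabla_n\Xi=0$ at $t=1$, as for Einstein's equation, and then $V=0$ gives $\nabla_n^2\Xi=0$. So all Cauchy data of this system vanish. Therefore $\Xi=0$ and $d=0$, and $g$ solves (1.1) in the gauge (3.2).

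Finally, (3.3) is itself a quasilinear wave system for $(h,\partial h,v)$, in which the equation for $v$ is homogeneous. Standard weighted energy estimates therefore propagate smoothness and the weighted norms of the data over bounded time intervals. In particular, $E(\sigma)$ is finite and continuous. A solution satisfying (3.6) for $\sigma<\sigma_*$ is smooth up to the uniformly spacelike hypersurface $\Sigma_{\sigma_*}$. It extends beyond it by the local theory and finite speed of propagation.
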